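\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\bo}{\overline{\omega}}
\newcommand{\bp}{\overline{\varphi}_L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The Laplacian Flow from K\"ahler Data to Holonomy $G_2$}
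\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove an analogue of Cao's convergence theorem for the $G_2$-Laplacian flow in which the limit has full holonomy $G_2$. Two matching asymptotically cylindrical K\"ahler $3$-folds with holomorphic volume forms, Ricci-flat or not, can be glued to give a closed $G_2$-structure on a compact simply connected $7$-manifold. We show that when the neck is long, the flow of this structure exists for all time and converges to a torsion-free $G_2$-structure. One neck length works for all deformations of the Ricci-flat blocks that vanish near the gluing region and have bounded potential and volume ratio. Thus the initial torsion can be arbitrarily large, and the initial volume can be an arbitrarily small fraction of the final one. This uniformity comes from an $L^2$ stability estimate for the Laplacian flow whose growth rate involves the torsion but not the curvature tensor.
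\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Cao \cite{Cao85}, the K\"ahler--Ricci flow carries every K\"ahler metric on a compact Calabi--Yau manifold to Yau's Ricci-flat metric \cite{Yau78}. Bryant \cite{Bry06} proposed the Laplacian flow
\begin{equation}\label{eqn-flow}
\partial_t\varphi_t=\Delta_d\varphi_t,\qquad d\varphi_t=0,
\end{equation}
as the corresponding tool in dimension $7$. Its purpose is to produce metrics with holonomy $G_2$, and a basic question is whether it can do so from initial data that are far from torsion-free.

The convergence theorems known to us are of two kinds. The first kind assumes that the initial structure is close to a torsion-free one. This is the setting of Xu--Ye \cite{XY09} and Lotay--Wei \cite{LW19}, and Li--Li \cite{LiLi26} recently showed that closeness in $C^0$ is enough. The second kind allows large data with a continuous symmetry. Examples are the results \cite{HWY18,FHY24} on the hypersymplectic flow of Fine--Yao \cite{FY18}, the semi-flat flows of Lambert--Lotay \cite{LL21}, and the theorem of Picard--Suan \cite{PS22}, which is our starting point. For a compact Calabi--Yau $3$-fold $V$ with holomorphic volume form $\Omega$ and any K\"ahler metric $\omega$, they showed that the flow of
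\begin{equation}\label{eqn-product}
\varphi=d\theta\wedge\omega+\Re\Omega\qquad\text{on }S^1\times V
\end{equation}
reduces to a complex Monge--Amp\`ere flow, the MA$^{\frac13}$ flow, and converges. A Killing field on a compact Ricci-flat manifold is parallel, so no result of the second kind can produce a compact manifold with holonomy $G_2$.

In this paper we obtain large data and full holonomy together. We work on the twisted connected sums of Kovalev \cite{Kov03} and Corti--Haskins--Nordstr\"om--Pacini \cite{CHNP15}. The input is a matching pair of asymptotically cylindrical K\"ahler $3$-folds $(V_\pm,\omega_\pm,\Omega_\pm)$, which we call \emph{blocks}; see \S\ref{subsect-TCS}. Truncating the manifolds $S^1\times V_\pm$ where the cylindrical coordinate $r$ is about $L$ and gluing the forms \eqref{eqn-product} gives a closed $G_2$-structure $\varphi_L$ on a compact simply connected manifold $M_L$. In the usual construction $\omega_\pm$ are Ricci-flat, so that the torsion of $\varphi_L$ is exponentially small in $L$. We make no such assumption.

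\begin{thm}\label{thm-main}
Let $(V_\pm,\omega_\pm,\Omega_\pm)$ be any matching pair of blocks. For all sufficiently large $L$, the Laplacian flow on $M_L$ with initial data $\varphi_L$ exists for all time and converges smoothly to a torsion-free $G_2$-structure whose metric has holonomy exactly $G_2$.
\end{thm}

The next theorem shows that the required neck length depends only on zeroth-order information about the K\"ahler potentials and the volume forms.

\begin{thm}\label{thm-uniform}
Let $(V_\pm,\bo_\pm,\Omega_\pm)$ be a matching pair of Ricci-flat blocks, with glued form $\bp$. For every $A\geq1$ and $\eta\in(0,1)$ there is $L_0$ such that the following holds for $L\geq L_0$. Let $u_\pm\in C^\infty(V_\pm)$ be supported in $\{r\leq(1-\eta)L\}$ and satisfy
\begin{equation}\label{eqn-hyp}
\bo_\pm+\ddb u_\pm>0,\qquad |u_\pm|\leq A,\qquad A^{-1}\leq\frac{(\bo_\pm+\ddb u_\pm)^3}{\bo_\pm^3}\leq A.
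\end{equation}
Then the Laplacian flow on $M_L$ with initial data
\begin{equation}\label{eqn-initial}
\varphi[u]=\bp+d\theta_+\wedge\ddb u_++d\theta_-\wedge\ddb u_-
\end{equation}
exists for all time. It converges smoothly to the pullback of Kovalev's torsion-free $G_2$-structure by a diffeomorphism isotopic to the identity.
\end{thm}

No bound is imposed on the initial metric, torsion or curvature. If the supports lie in a fixed compact set, the bound on $|u_\pm|$ follows from the volume bound by Moser iteration, as in Yau's theorem. The following consequence measures the size of the basin of attraction by quantities that are invariant under diffeomorphisms.

\begin{cor}\label{cor-large}
For every $\epsilon>0$ there are a compact $7$-manifold $M$, a torsion-free $G_2$-structure $\varphi_\infty$ on $M$ with holonomy $G_2$, and closed $G_2$-structures $\varphi^j\in[\varphi_\infty]$ with torsion forms $\tau^j$, such that
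\[
\Vol(M,\varphi^j)<\epsilon\Vol(M,\varphi_\infty),\qquad \int_M|\tau^j|^2\vol_{\varphi^j}\longrightarrow\infty,
\]
and the Laplacian flow of every $\varphi^j$ converges to $\varphi_\infty$ up to isotopy.
\end{cor}

To prove the theorems we run the MA$^{\frac13}$ flow on each block up to time $L^{7/4}$, which is long enough for the torsion to decay and short enough that the two halves barely interact. We glue the two flows, show that a true solution stays near the result, and finish with an energy argument.

\begin{rmk}
The main difficulty in Theorem \ref{thm-uniform} is near $t=0$. The flow leaves the ansatz \eqref{eqn-product} at once, by an amount of order $e^{-cL^2/t}$, while our bound on the curvature is only $e^{C/t}$. A stability estimate with rate $\sup|\Rm|$ would be useless here. In \S\ref{sect-stability} we prove, for arbitrary closed $G_2$-structures on compact manifolds, a stability estimate with rate $C_0\sup|\tau|^2$, where $C_0$ is an absolute constant. Since $-\frac12|\tau|^2$ is the scalar curvature, this plays the role that the Anderson--Chow estimate \cite{AC05} plays for the $3$-dimensional Ricci flow in work of Bamler--Kleiner \cite{BK22}. Its proof is different and rests on Stokes' theorem.
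\end{rmk}

\begin{rmk}
The proof of Theorem \ref{thm-main} uses the Ricci-flat metrics on the blocks \cite{HHN15} as background metrics. It does not use the perturbation theorems of Joyce \cite{Joy00} or Kovalev, since the flow itself constructs the limit. The limits live on known manifolds. We do not treat general closed $G_2$-structures on $M_L$, and we do not know whether $L_0$ can be chosen independently of $A$.
\end{rmk}

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $\|\cdot\|$ is the $L^2$ norm.

\section{Preliminaries on \texorpdfstring{$G_2$}{G2}-Structures}

\subsection{Closed \texorpdfstring{$G_2$}{G2}-Structures and the Laplacian Flow}

We follow the conventions of \cite{Bry06}, where the facts below can be found. A $G_2$-structure $\varphi$ determines a metric $g$, a Hodge star $\star$ and a $4$-form $\psi=\star\varphi$. We write $*$ for universal contractions using $g$ and $\varphi$. Every $2$-form splits as $\beta=X\hook\varphi+\beta_{14}$ with $\beta_{14}\in\Omega^2_{14}$, and
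\begin{gather}
\beta\wedge\psi=3\star X^\flat,\qquad \star\beta+\beta\wedge\varphi=3X^\flat\wedge\psi=3\star(X\hook\varphi),\label{eqn-two-forms}\\
|\beta|^2\vol=|\beta\wedge\psi|^2\vol-\beta\wedge\beta\wedge\varphi.\label{eqn-norm}
\end{gather}
The derivative of $\varphi\mapsto\psi$ in the direction of a $3$-form $\chi$ is
\begin{equation}\label{eqn-linearize}
\star\big(\tfrac73\pi_1\chi+2\pi_7\chi-\chi\big).
\end{equation}

Suppose that $\varphi$ is closed. Its torsion form $\tau=d^*\varphi\in\Omega^2_{14}$ satisfies
\[
d\psi=\tau\wedge\varphi=-\star\tau,\qquad d^*\tau=0,\qquad \nabla\varphi=\tau*\psi,\qquad \Ric=\nabla\tau*\varphi+\tau*\tau,
\]
and the scalar curvature is $-\frac12|\tau|^2$. Moreover $\Delta_d\varphi=d\tau\in\frac17|\tau|^2\varphi+\Omega^3_{27}$. Hence the variation $\dot\varphi=d\tau$ induces
\begin{equation}\label{eqn-variation}
\dot\psi=\tfrac13|\tau|^2\psi-\star d\tau,\qquad \dot g=\nabla\tau*\varphi.
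\end{equation}

We will use the following results.

\begin{thm}\label{thm-known}
Let $\varphi_0$ be a closed $G_2$-structure on a compact manifold.
\begin{enumerate}
\item[(a)] \cite{BX11,LW17} The flow \eqref{eqn-flow} has a unique maximal solution, which continues as long as $|\Rm|+|\nabla\tau|$ is bounded. If $|\Rm|+|\nabla\tau|\leq B$ at $t=0$, then this quantity is at most $CB$ on $[0,c/B]$.
\item[(b)] \cite{LW17} If $|\Rm|+|\nabla\tau|\leq B$ on $[t-s,t]$ with $s>0$, then at time $t$ each covariant derivative of $\Rm$ and $\tau$ is bounded in terms of $B$, $s$ and its order.
\item[(c)] \cite{LW19} Every torsion-free $\varphi_\infty$ has a $C^\infty$ neighbourhood $\mathcal U$ such that, if $\varphi_0\in\mathcal U\cap[\varphi_\infty]$, the flow exists for all time and converges smoothly to $\varphi_\infty$ up to isotopy.
\end{enumerate}
\end{thm}

\subsection{K\"ahler \texorpdfstring{$3$}{3}-Folds and their Associated \texorpdfstring{$G_2$}{G2}-Structures}

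Let $\omega$ be a K\"ahler form on a $3$-fold with holomorphic volume form $\Omega$. Define $H>0$ by
\[
\tfrac16\omega^3=\tfrac14H^3\Re\Omega\wedge\Im\Omega .
\]
The computations of Picard--Suan \cite[\S2.3, \S3.2]{PS22}, in whose notation $H=2|\Omega|_\omega^{-2/3}$, show that the form \eqref{eqn-product} has
\begin{equation}\label{eqn-ansatz}
\begin{gathered}
g=H^2d\theta^2+H^{-1}g_\omega,\qquad \vol=\tfrac14H\,d\theta\wedge\Re\Omega\wedge\Im\Omega,\\
\tau=\nabla H\hook(2\,d\theta\wedge\omega-\Re\Omega),\qquad |\tau|^2=6H^{-1}|dH|_\omega^2,
\end{gathered}
\end{equation}
where $\nabla H$ is the gradient for $g_\omega$. Put $d^c=\frac i2(\overline\partial-\partial)$, so that $dd^c=\ddb$ and $\nabla H\hook\omega=2d^cH$. Suppose that $\omega_t=\bo+\ddb u_t$ solves the MA$^{\frac13}$ flow
\begin{equation}\label{eqn-MA}
\partial_tu=6(H-1).
\end{equation}
Then \eqref{eqn-ansatz} gives
\begin{equation}\label{eqn-reduction}
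\partial_t(-d\theta\wedge d^cu)=\tau+\nabla H\hook\varphi .
\end{equation}
Applying $d$ yields $\partial_t\varphi=\Delta_d\varphi+\mathcal L_{\nabla H}\varphi$, which is the Laplacian flow up to diffeomorphisms. This is the correspondence found in \cite{PS22}.

\subsection{Twisted Connected Sums}\label{subsect-TCS}

\begin{defn}
A \emph{block} is a simply connected K\"ahler $3$-fold $(V,\omega)$ with a holomorphic volume form $\Omega$ and a smooth proper function $r\colon V\to[0,\infty)$, subject to the following conditions. On $\{r\geq1\}$ the function $r$ is pluriharmonic and is the first coordinate of a diffeomorphism onto $[1,\infty)\times S^1_\vartheta\times\Sigma$, where $(\Sigma,\omega^I,\omega^J,\omega^K)$ is a hyperk\"ahler K3 surface. There
\[
\omega=dr\wedge d\vartheta+\omega^I+d\varrho,\qquad \Omega=(d\vartheta-i\,dr)\wedge(\omega^J+i\omega^K)+d\varsigma,
\]
where $\varrho$, $\varsigma$ and all their derivatives are $O(e^{-\delta r})$ for some $\delta>0$. The block is \emph{Ricci-flat} if $H\equiv1$. Two blocks $V_\pm$ \emph{match} if we are given a diffeomorphism $\Sigma_+\to\Sigma_-$ that pulls $(\omega_-^I,\omega_-^J,\omega_-^K)$ back to $(\omega_+^J,\omega_+^I,-\omega_+^K)$.
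\end{defn}

Many matching pairs are constructed in \cite{Kov03,CHNP15}. There $V$ is the complement of a fibre $\{z=0\}$ in a K3 fibration over $\mathbb P^1$, and $r=-\log|z|$ on the end.

All circles have length $2\pi$. Fix a smooth function $\rho$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. In \eqref{eqn-product}, replace $\omega$ by $\omega-d(\rho(r-L)\varrho)$ and $\Omega$ by $\Omega-d(\rho(r-L)\varsigma)$. Glue the two manifolds $S^1\times\{r\leq L+2\}$ along their boundaries, using the map $\Sigma_+\to\Sigma_-$ and setting $\theta_\pm=\vartheta_\mp$. For large $L$ the two $3$-forms fit together to a closed $G_2$-structure $\varphi_L$ on a compact manifold $M_L$.

The manifold $M_L$ is simply connected by van Kampen's theorem, so every torsion-free $G_2$-structure on it has holonomy $G_2$ \cite[Proposition 10.2.2]{Joy00}. The structures $\varphi_L$ have bounded geometry uniformly in $L$, and volume at most $CL$. For Ricci-flat blocks we write $\bp$. Its torsion $\overline\tau$ is supported in $\{r\geq L\}$ and is $O(e^{-cL})$ in every $C^k$ norm.

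\begin{lem}\label{lem-primitive}
Every exact $3$-form $\chi$ on $(M_L,\varphi_L)$ has a primitive $\beta$ with $\|\beta\|\leq CL\|\chi\|$.
\end{lem}

\begin{proof}
Fix a large $L_1$ and identify $M_L$ with $M_{L_1}$ by reparametrizing $r$, with a stretch factor between $1$ and $CL$. Under this identification the squared $L^2$ norm of any form changes by a factor between $(CL)^{-1}$ and $CL$. Now apply Hodge theory on the fixed manifold $M_{L_1}$.
\end{proof}

\section{The \texorpdfstring{MA$^{\frac13}$}{MA1/3} Flow on a Block}\label{sect-MA}

On compact manifolds the flow \eqref{eqn-MA} was studied by Picard--Zhang \cite{PZ19}. For the K\"ahler--Ricci flow with cylindrical ends, see Lott--Zhang \cite{LZ16}. We need estimates with explicit dependence on time.

Let $(V,\bo,\Omega)$ be a Ricci-flat block, so that $H^3=\omega^3/\bo^3$. Let $u_0\in C^\infty(V)$ satisfy, for some $a\in[-A,A]$ and $r_0\geq1$,
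\begin{equation}\label{eqn-admissible}
\bo+\ddb u_0>0,\qquad A^{-1}\leq H^3\leq A,\qquad |u_0-ar|\leq A,\qquad u_0=ar\ \text{ on }\{r\geq r_0\}.
\end{equation}
In this section constants depend only on the block and on $A$. In particular they do not depend on $r_0$. Put
\[
b(t)=e^{1+1/t}.
\]

\begin{prop}\label{prop-MA}
The flow \eqref{eqn-MA} starting at $u_0$ exists for all time, and for $t>0$:
\begin{enumerate}
\item[(a)] $A^{-1}\leq H^3\leq A$ and $|dH|^2_{\omega_t}\leq C/(t+t^2)$;
\item[(b)] $\omega_t\geq b(t)^{-C}\bo$ and $\|\omega_t\|_{C^k(V,\bo)}\leq b(t)^{C_k}$ for every $k$;
\item[(c)] $|u_t-ar|\leq6At\,e^{-c(r-r_0)^2/t}$ on $\{r\geq r_0\}$.
\end{enumerate}
\end{prop}

The proof occupies this section. Since $V$ has bounded geometry, there is a short-time solution for which $u_t-ar$, all its derivatives, and $\omega_t^{-1}$ are bounded. The maximum principle holds in this class. It suffices to prove the estimates on the maximal interval of existence, since (b) then shows that this interval is infinite. Write $\omega_t=ig_{p\bar q}dz^p\wedge d\bar z^q$ and
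\[
\Box=\partial_t-2Hg^{p\bar q}\nabla_p\nabla_{\bar q}.
\]
Differentiating \eqref{eqn-MA} gives $\Box H=0$, which proves the bounds on $H$.

\subsection{Barriers}

Let $\mathcal P(v)=\partial_tv-6(H(v)-1)$, and let $\overline\Delta=2\tr_{\bo}\ddb$ be the Riemannian Laplacian of $\bo$. When $|\ddb v|_{\bo}\leq\frac12$,
\begin{equation}\label{eqn-P}
\mathcal P(v)=(\partial_t-\overline\Delta)v+O(|\ddb v|_{\bo}^2).
\end{equation}

To prove (c), let $v=6At\,e^{-\kappa x^2}$ on $\{r\geq r_0\}$, where $x=(r-r_0)/\sqrt t$. Then
\[
0<\partial_tv=6A(1+\kappa x^2)e^{-\kappa x^2}\leq6A,\qquad |\ddb v|\leq C|\partial_r^2v|\leq4C\kappa\,\partial_tv,
\]
because $r$ is pluriharmonic. For small $\kappa$ it follows that $\pm\mathcal P(ar\pm v)\geq0$. On $\{r=r_0\}$ we have $|u_t-ar|\leq6At=v$, so (c) follows by comparison.

When $a\neq0$ the function $u_t-ar$ does not stay bounded, and we need a more accurate model.

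\begin{lem}\label{lem-barrier}
There is a function $U$ on $V\times[0,\infty)$ with
\[
|u_t-aU|\leq C,\qquad |U-r|\leq C\sqrt{1+t},\qquad |\partial_tU|+|dU|\leq C,\qquad |a\,\ddb U|_{\bo}\leq\tfrac12 .
\]
\end{lem}

\begin{proof}
The function $\overline\Delta r$ has compact support and non-zero integral. So there is $c_0$ such that the exponentially decaying function $\overline\Delta(r+c_0)^2-2$ has integral zero. It is then the Laplacian of an exponentially decaying function; see \cite[\S2]{HHN15}. After decreasing $\delta$, we obtain $q=(r+c_0)^2+O(e^{-\delta r})$ with
\[
\overline\Delta q=2,\qquad \overline\nabla^2q=2\,dr^2+O(e^{-\delta r}),\qquad dq\otimes dq=4q\,dr^2+O(e^{-\delta r}).
\]
Let $\phi$ be the entire function for which $\sqrt s\,\phi(x^2/s)$ solves the heat equation on the line with initial value $|x|$. Then $\phi'$ and $\phi''$ are bounded on $[-1,\infty)$, and
\[
\tfrac12\phi(y)-y\phi'(y)=2\phi'(y)+4y\phi''(y)=\pi^{-1/2}e^{-y/4}.
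\]
Put $s=t+s_0$, with $s_0$ large, and
\[
U=\sqrt s\,\phi(q/s),\qquad Q=e^{-q/4s},\qquad \mu=Q+e^{-2\delta^2s}.
\]
Considering $r\leq2\delta s$ and $r\geq2\delta s$ separately shows that $e^{-\delta r}\leq C\mu$. The chain rule now gives, with $C$ independent of $s_0$,
\begin{align*}
|(\partial_t-\overline\Delta)U|&\leq Cs^{-3/2}\mu,& |\overline\nabla^2U|^2&\leq Cs^{-1}\mu,\\
(\partial_t-\overline\Delta)Q&\geq\frac Q{2s}-Cs^{-2}\mu,& |\overline\nabla^2Q|^2&\leq Cs^{-2}\mu .
\end{align*}
By \eqref{eqn-P}, if $K\geq1$ and $s_0$ is large in terms of $K$, then
\[
\pm\mathcal P(aU\pm KQ)\geq\frac{KQ}{2s}-C_1\Big(\frac1s+\frac{K^2}{s^2}\Big)\mu ,
\]
where $C_1\geq1$ does not depend on $K$ or $s_0$. Take $K=4C_1$ and $s_0\geq K^2$. The right side is then at least $-2C_1e^{-2\delta^2s}$, which is integrable in time. Since $u_0-aU$ is bounded at $t=0$, comparison gives $|u_t-aU|\leq C$. The other bounds follow from the definition of $U$.
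\end{proof}

\subsection{Estimates for the Torsion and the Metric}

Since $R_{p\bar q}=-3(\log H)_{p\bar q}$, the metric evolves by
\begin{equation}\label{eqn-metric}
\partial_tg_{p\bar q}=6H_{p\bar q}=-2HR_{p\bar q}+6H^{-1}H_pH_{\bar q}.
\end{equation}
Let $G=g^{p\bar q}H_pH_{\bar q}=\frac12|dH|^2_\omega$. The Ricci term in \eqref{eqn-metric} cancels the one in the Bochner formula, and
\begin{equation}\label{eqn-G}
\begin{aligned}
\Box G&=-6H^{-1}G^2+4G\,g^{p\bar q}H_{p\bar q}-2H|\nabla\nabla H|^2-2H|\nabla\overline\nabla H|^2\\
&=-2H|\nabla\nabla H|^2-2H\big|\nabla\overline\nabla H-H^{-1}G\,g\big|^2\leq0 .
\end{aligned}
\end{equation}
In this formula $\nabla$ and $\overline\nabla$ are the $(1,0)$ and $(0,1)$ parts of the connection of $\omega_t$. The square completes exactly because the dimension is $3$. Also $\Box(H-1)^2=-4HG$. Let $m(t)=\sup_V|H-1|$. The maximum principle applied to $c(t-s)G+(H-1)^2$ gives
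\begin{equation}\label{eqn-gradient}
G(t)\leq\frac{C\,m(s)^2}{t-s}\qquad(0\leq s<t).
\end{equation}

Let $w=\tr_{\omega_t}\bo$, and let $\Psi$ be the difference of the connections of $\omega_t$ and $\bo$. The Chern--Lu computation and \eqref{eqn-metric}, whose last term has a favourable sign, give
\begin{equation}\label{eqn-ChernLu}
\Box w\leq CHw^2-2Hg^{i\bar j}g^{k\bar l}\,\overline g_{p\bar q}\Psi^p_{ik}\overline{\Psi^q_{jl}},\qquad \Box\log w\leq CHw .
\end{equation}
By Lemma \ref{lem-barrier}, $\Box(u-aU)\geq Hw-C$. We use a weight that vanishes at $t=0$, as in the smoothing estimates of \cite{ST17,SzT11}. For large $C_2$,
\[
\Box\Big(\frac t{1+t}\log w-C_2(u-aU)\Big)\leq\max(\log w,0)-Hw+C .
\]
The right side is negative where $w$ is large, and elsewhere the function in parentheses is bounded above. Hence it is bounded above everywhere, and $w\leq b(t)^C$. Together with the bounds on $H$, this gives
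\begin{equation}\label{eqn-C2}
b(t)^{-C}\bo\leq\omega_t\leq b(t)^C\bo .
\end{equation}

\subsection{Higher Derivatives}

We need bounds that are polynomial in $b(t)$, so we use Calabi's third-order estimate in the form given in \cite{PSS07}. Fix $t_1>0$ and let $I=[t_1-\ell,t_1]$, where $\ell=\min(t_1/2,1)$. Choose $\Lambda=b(t_1)^C$ so that $\ell^{-1}\leq\Lambda$, and so that $G\leq\Lambda$ and $\Lambda^{-1}\bo\leq\omega_t\leq\Lambda\bo$ on $I$.

We have $\partial_t\Psi^k_{ij}=g^{k\bar l}\nabla_i\partial_tg_{j\bar l}$. The Bianchi identity gives $g^{p\bar q}\nabla_p\nabla_{\bar q}\Psi^k_{ij}=\nabla^{\bar q}\overline R_{i\bar qj}{}^k-\nabla_iR_j{}^k$, where $\overline R$ is the curvature of $\bo$. Therefore
\[
\Box\Psi^k_{ij}=-2H_iR_j{}^k+6\nabla_i(H^{-1}H_jH^k)-2H\nabla^{\bar q}\overline R_{i\bar qj}{}^k .
\]
Let $S=|\Psi|^2_{\omega_t}$, and let $D^2H$ be the full Hessian of $H$ for $\omega_t$. In $\Box S$, the Ricci terms from differentiating the norm in time cancel those from commuting derivatives. Since $|\Ric|\leq C(|D^2H|+G)$, we get
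\[
\Box S\leq CGS+C\sqrt S\big(\sqrt G\,|D^2H|+G^{3/2}\big)+\Lambda^C(S+1)\leq|D^2H|^2+\Lambda^{C}(S+1).
\]
From \eqref{eqn-G} and \eqref{eqn-ChernLu},
\[
\Box G\leq-c|D^2H|^2+\Lambda^C,\qquad \Box w\leq-c\Lambda^{-1}S+\Lambda^C .
\]
For large $C_3$ and then large $C_4$, it follows that
\[
\Box\big((t-t_1+\ell)(S+C_3G)+\Lambda^{C_4}w\big)\leq\Lambda^C .
\]
Thus $S\leq\Lambda^C$ on the second half of $I$.

On that half, work in holomorphic charts of uniform size. The coefficients $g_{p\bar q}$ are Lipschitz in space with constant $\Lambda^C$. They satisfy $\partial_tg_{p\bar q}=6H_{p\bar q}$ with $H$ bounded. Mollifying in space at scale $c|t-t'|^{1/3}$ therefore gives $|g(t)-g(t')|\leq\Lambda^C|t-t'|^{1/3}$. The local oscillation of $u$ is bounded by Lemma \ref{lem-barrier}, and $|\overline\Delta u|\leq\Lambda^C$, so $|du|\leq\Lambda^C$. Each coordinate derivative of $u$ solves
\[
\Box(\partial_ju)=2H(g^{p\bar q}-\overline g^{p\bar q})\,\partial_j\overline g_{p\bar q}.
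\]
After a linear change of coordinates and a rescaling, this equation is uniformly parabolic with uniformly H\"older coefficients on parabolic cylinders of original radius $\Lambda^{-C}$. The Schauder estimates, applied repeatedly, bound each derivative of $u$ by a power of $\Lambda$. This proves (b).

\subsection{Decay of the Torsion}

By \eqref{eqn-gradient} with $s=t/2$, part (a) will follow from $m(t)\leq Ct^{-1/2}$. Let $\epsilon\in(0,1)$, suppose that $\ell=\epsilon\sqrt t\geq2$, and fix $x\in V$. Choose a function $\zeta=\zeta(r)\in[0,1]$ with $|\zeta''|\leq C\ell^{-2}$ which is constant on $\{r\leq1\}$, equals $1$ where $|r-r(x)|\leq\ell$, and vanishes where $|r-r(x)|\geq5\ell$. The form $\Xi=\omega_t^2+\omega_t\wedge\bo+\bo^2$ is closed, and it is bounded by \eqref{eqn-C2}. Since $|u-ar|\leq C\sqrt t$,
\[
\int_V\zeta(H^3-1)\,\bo^3=a\int_V\zeta\,\ddb r\wedge\Xi+\int_V(u-ar)\,\ddb\zeta\wedge\Xi=O(\epsilon^{-1}).
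\]
Now $\int\zeta\,\bo^3\geq c\ell$, and by \eqref{eqn-gradient} the oscillation of $H$ on the support of $\zeta$ is at most $C\epsilon\,m(t/2)$. As $x$ was arbitrary,
\[
m(t)\leq C_5\epsilon\,m(t/2)+C\epsilon^{-2}t^{-1/2}.
\]
Fix $\epsilon$ with $C_5\epsilon\leq\frac12$. Then $f(t)=\sqrt t\,m(t)$ satisfies $f(t)\leq2^{-1/2}f(t/2)+C$ for $t\geq4\epsilon^{-2}$, so $f$ is bounded. This completes the proof of Proposition \ref{prop-MA}. \qed

\section{Stability of Approximate Solutions}\label{sect-stability}

In this section $M$ is any compact $7$-manifold and $\sigma$ is a closed $G_2$-structure with dual form $\psi$ and torsion $\tau$. All norms and operators are those of $\sigma$. Constants are absolute, or depend only on the number of derivatives involved.

\subsection{The Evolution Equation for a Potential}

The following gauge fixing is a form of the one due to Bryant--Xu \cite{BX11}; see also \cite{BV20}.

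\begin{lem}\label{lem-gauge}
Let $\varphi=\sigma+\chi$ be closed, with $|\chi|$ smaller than an absolute constant. There are a vector field $W$, linear in $(\chi,\nabla\chi)$, and a $1$-form $\xi$, linear in $\chi$, such that
\[
\tau_\varphi+W\hook\varphi=\tau-d^*\chi+2\,d\xi+F(\chi),\qquad F(\chi)=\Phi_1(\chi)*\chi*\tau+\Phi_2(\chi)*\chi*\nabla\chi .
\]
Here $\Phi_1$ and $\Phi_2$ are universal smooth $G_2$-equivariant functions.
\end{lem}

\begin{proof}
Write $\pi_1\chi=f\sigma$ and $\pi_7\chi=\star(\xi\wedge\sigma)$. We have $\tau_\varphi=-\star_\varphi d\star_\varphi\varphi$. By \eqref{eqn-linearize}, up to terms of the form $F$,
\[
\tau_\varphi=\tau-d^*\chi+\tfrac73d^*(f\sigma)+2\,d^*\!\star(\xi\wedge\sigma).
\]
Here $d^*(f\sigma)=f\tau-\nabla f\hook\sigma$, and $d^*\!\star(\xi\wedge\sigma)=-\star(d\xi\wedge\sigma)=d\xi-3\pi_7d\xi$ by \eqref{eqn-two-forms}. Define $W$ by $W\hook\sigma=\frac73\nabla f\hook\sigma+6\pi_7d\xi$. The remaining term $W\hook\chi$ is of the form $F$.
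\end{proof}

Now let $\sigma_t$ be a smooth family of closed $G_2$-structures satisfying
\begin{equation}\label{eqn-approx}
\partial_t\sigma=d(\tau+E)
\end{equation}
for some $2$-form $E$, which we regard as an error. Consider the equation
\begin{equation}\label{eqn-beta}
\partial_t\beta=-\Delta_d\beta+F(d\beta)-E
\end{equation}
for a $2$-form $\beta$. It is a quasilinear, strongly parabolic system while $|d\beta|$ is small. So it has a short-time solution, which continues while $|d\beta|$ stays small and $\beta$ stays bounded in $C^3$. For $\varphi=\sigma+d\beta$, Lemma \ref{lem-gauge} gives
\begin{equation}\label{eqn-exact}
\tau+E+\partial_t\beta+d\nu=\tau_\varphi+W\hook\varphi,\qquad \nu=d^*\beta+2\xi .
\end{equation}
Thus $\partial_t\varphi=\Delta_d\varphi+\mathcal L_W\varphi$, with the Laplacian of $\varphi$. Pulling back by the isotopy generated by $-W$ gives the Laplacian flow starting at $\sigma_0+d\beta_0$.

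\subsection{The Variation of the \texorpdfstring{$L^2$}{L2} Norm}

The metric of $\sigma_t$ moves at the rate $|\nabla\tau|$, which has the size of the curvature. Integrating by parts naively would bring in $\|\nabla\beta\|$, and the Weitzenb\"ock formula would then bring the curvature back. The next lemma avoids both.

\begin{lem}\label{lem-key}
Fix a $2$-form $\beta$, and let $\mathcal V(\beta)$ be the derivative of $\int_M|\beta|^2\vol$ under the variation $\dot\sigma=d\tau$. With $\lambda=\sup_M|\tau|$,
\[
|\mathcal V(\beta)|\leq C\lambda\|\beta\|\,\mathcal N,\qquad\text{where }\ \mathcal N=\|d\beta\|+\|d^*\beta\|+\lambda\|\beta\| .
\]
\end{lem}

\begin{proof}
Write $\beta=X\hook\sigma+\beta_{14}$. We first show that
\begin{equation}\label{eqn-nablaX}
\|\nabla X\|\leq C\mathcal N .
\end{equation}
Applying $d$ to the identities \eqref{eqn-two-forms} gives
\[
3\,d\star X^\flat=d\beta\wedge\psi+\beta\wedge d\psi,\qquad 3\,dX^\flat\wedge\psi=d\star\beta+d\beta\wedge\sigma+3X^\flat\wedge d\psi .
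\]
By \eqref{eqn-norm} and Stokes' theorem, $\|dX^\flat\|=\|dX^\flat\wedge\psi\|$. Hence $\|dX^\flat\|+\|d^*X^\flat\|\leq C\mathcal N$. One integration by parts shows that
\begin{equation}\label{eqn-parts}
\Big|\int_M\nabla\tau*X*X\Big|\leq C\lambda\|X\|\big(\|\nabla X\|+\lambda\|X\|\big).
\end{equation}
The Bochner formula reads $\|\nabla X\|^2=\|dX^\flat\|^2+\|d^*X^\flat\|^2-\int\Ric(X,X)$. Since $\Ric=\nabla\tau*\sigma+\tau*\tau$, we obtain \eqref{eqn-nablaX} from \eqref{eqn-parts}.

Next we differentiate \eqref{eqn-norm}. Using \eqref{eqn-two-forms} and \eqref{eqn-variation},
\[
\mathcal V(\beta)=-\int_M\beta\wedge\beta\wedge d\tau-6\int_M\langle X^\flat\wedge\beta,d\tau\rangle+\int_M\nabla\tau*X*X+O(\lambda^2\|\beta\|^2).
\]
The first term equals $2\int d\beta\wedge\beta\wedge\tau$, and the third is controlled by \eqref{eqn-nablaX} and \eqref{eqn-parts}. For the second, Cartan's formula gives
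\begin{align*}
d^*(X^\flat\wedge\beta)&=-\nabla_X\beta-X^\flat\wedge d^*\beta+\nabla X*\beta\\
&=-d(X\hook\beta)-X\hook d\beta-X^\flat\wedge d^*\beta+\nabla X*\beta .
\end{align*}
The exact term is $L^2$-orthogonal to $\tau$, because $d^*\tau=0$. The other terms, paired with $\tau$, are bounded by $C\lambda\|\beta\|\mathcal N$.
\end{proof}

\subsection{Energy Estimates}

\begin{prop}\label{prop-energy}
Let $\beta$ solve \eqref{eqn-beta}, with $|d\beta|$ smaller than an absolute constant.
\begin{enumerate}
\item[(a)] There is an absolute constant $C_0$ such that
\[
\frac d{dt}\|\beta\|^2\leq C_0\sup_M\big(|\tau|^2+|\nabla E|+|\nabla d\beta|^2\big)\,\|\beta\|^2+2\|E\|\,\|\beta\| .
\]
\item[(b)] For each $k\geq10$ there is $N=N(k)$ with the following property. Suppose that at some time, for some $B\geq2$,
\begin{equation}\label{eqn-bounded}
\inj\geq B^{-1},\qquad |\nabla^j\Rm|+|\nabla^j\tau|+|\nabla^jE|\leq B\quad(0\leq j\leq k+1).
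\end{equation}
Then $\|\beta\|_{C^{k-4}}^2\leq B^{N/2}\|\beta\|_{H^k}^2$. If also $\|\beta\|^2_{H^k}\leq B^{-N}$, then at that time
\[
\frac d{dt}\|\beta\|_{H^k}^2\leq B^N\|\beta\|^2+\|E\|_{H^k}^2 .
\]
\end{enumerate}
\end{prop}

The right side in (b) contains only the $L^2$ norm of $\beta$. So the curvature bound $B$ is never exponentiated when the two inequalities are integrated.

\begin{proof}
(a) By \eqref{eqn-approx} and \eqref{eqn-beta},
\[
\frac d{dt}\|\beta\|^2\leq-2\|d\beta\|^2-2\|d^*\beta\|^2+2\int_M\langle F-E,\beta\rangle+\mathcal V(\beta)+C\sup|\nabla E|\,\|\beta\|^2 .
\]
We have $|F|\leq C(|\tau|+|\nabla d\beta|)|d\beta|$. The claim follows from Lemma \ref{lem-key} and Young's inequality.

(b) The first assertion is the Sobolev inequality on balls of radius $cB^{-1}$. For large $N$, the assumption $\|\beta\|^2_{H^k}\leq B^{-N}$ therefore makes $\|\beta\|_{C^{k-4}}$ as small as we wish.

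Consider a term of $\nabla^jF$ with $j\leq k-1$. Since $k\geq10$, at most one of its factors carries more than $k-4$ derivatives of $\beta$. A factor with $k+1$ derivatives occurs only in $\Phi_2*d\beta*\nabla^kd\beta$. Hence
\[
\|F\|_{H^{k-1}}\leq C\sup|d\beta|\,\|\nabla^{k+1}\beta\|+B^C\|\beta\|_{H^k}.
\]
Differentiate \eqref{eqn-beta} up to $k$ times. Commuting $\nabla^j$ with $\partial_t$ and $\Delta_d$ produces terms of order at most $j$ in $\beta$, with coefficients bounded by $B^C$. Integrating by parts once in the term containing $\nabla^kF$, we find
\[
\frac d{dt}\|\beta\|_{H^k}^2\leq-\|\nabla^{k+1}\beta\|^2+B^C\|\beta\|_{H^k}^2+\|E\|_{H^k}^2 .
\]
On any compact manifold $\|\nabla^j\beta\|^2\leq C\|\nabla^{j-1}\beta\|\,\|\nabla^{j+1}\beta\|$, with $C$ depending only on the dimension. So for large $N$ we have $B^C\|\beta\|_{H^k}^2\leq\|\nabla^{k+1}\beta\|^2+B^N\|\beta\|^2$.
\end{proof}

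\section{A Solution from Two \texorpdfstring{MA$^{\frac13}$}{MA1/3} Flows}\label{sect-gluing}

From now on constants may depend on the blocks, $A$ and $\eta$, but not on $L$ or on the potentials. We take $L$ large and put
\[
T=L^{7/4}.
\]

\begin{prop}\label{prop-T}
In the situation of Theorem \ref{thm-main} or Theorem \ref{thm-uniform}, the Laplacian flow exists on $[0,T]$. At time $T$ it satisfies
\begin{equation}\label{eqn-final}
\inj\geq C^{-1},\qquad |\Rm|+|\nabla\tau|\leq C,\qquad \|\tau\|\leq CL^{-5/4},
\end{equation}
and every exact $3$-form $\chi$ has a primitive of $L^2$ norm at most $CL\|\chi\|$.
\end{prop}

\subsection{The Initial Data}

In Theorem \ref{thm-uniform}, the potentials satisfy \eqref{eqn-admissible} with $a=0$ and $r_0=(1-\eta)L$. We now put the data of Theorem \ref{thm-main} in nearly the same form.

Let $(V,\omega,\Omega)$ be a block. Let $h=h(r)$ be constant on $\{r\leq1\}$ and equal to $ar$ for large $r$. For any $a$ we can make $h''$ so small that $\omega'=\omega-\ddb h$ is K\"ahler. By Stokes' theorem, $\int_V(\omega^3-\omega'^3)$ is a fixed non-zero multiple of $a$. So we can choose $a$ with
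\[
\int_V\big(\tfrac16\omega'^3-\tfrac14\Re\Omega\wedge\Im\Omega\big)=0 .
\]
Under this condition, the asymptotically cylindrical Calabi--Yau theorem \cite[Theorem 4.1]{HHN15} gives a function $f$, decaying exponentially with all derivatives, such that $\bo=\omega'-\ddb f$ is K\"ahler with $H\equiv1$.

Do this on both sides. The Ricci-flat blocks $(V_\pm,\bo_\pm,\Omega_\pm)$ match, and we glue them using the primitives $\varrho-d^c(f+h-ar)$. On each side let
\[
u=h+\big(1-\rho(r+1-L/2)\big)f .
\]
These potentials satisfy \eqref{eqn-admissible} with $r_0=L/2$ and with $A$ independent of $L$, and we set $\eta=\frac12$. The forms $\ddb u_\pm$ have compact support, so \eqref{eqn-initial} still makes sense. We have
\begin{equation}\label{eqn-beta0}
\varphi_L=\varphi[u]+d\beta_0,\qquad \|\beta_0\|_{H^{10}}\leq e^{-cL}.
\end{equation}
The metrics $\bo+\ddb u$ have bounded geometry uniformly in $L$. By short-time existence, the same is true of their MA$^{\frac13}$ flows on a fixed time interval. So in this case Proposition \ref{prop-MA} holds with $b(t)$ replaced by a constant, and with $|dH|^2\leq C/(1+t)^2$.

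In the case of Theorem \ref{thm-uniform} we put $\beta_0=0$.

\subsection{The Flow on the Neck}

The torsion of $\bp$ is small, but we need an error that vanishes to infinite order at $t=0$. We therefore let $\bp$ flow as well. Let $\gamma$ solve \eqref{eqn-beta} for the constant family $\sigma=\bp$, with $E=-\overline\tau$ and $\gamma(0)=0$.

\begin{lem}\label{lem-neck}
Fix $j$. For large $L$ the solution $\gamma$ exists on $[0,T]$ and $\|\gamma\|_{C^j}\leq e^{-cL}$. On $\{r\leq(1-\eta/3)L\}$ its $C^j$ norm is at most $Ce^{-cL^2/t}$.
\end{lem}

\begin{proof}
Take $k\geq\max(10,2j+8)$. As long as $\|\gamma\|_{H^k}\leq L^{-2}$, Proposition \ref{prop-energy}(a) gives $\frac d{dt}\|\gamma\|\leq L^{-2}\|\gamma\|+\|\overline\tau\|$. So $\|\gamma\|\leq e^{-cL}$ for $t\leq T$, and then $\|\gamma\|_{H^k}\leq e^{-cL}$ by part (b). This improves the assumed bound and proves the first claim.

In particular $|F(d\gamma)|\leq L^{-1}|d\gamma|$. Let $p=\max(L-r,0)$, which vanishes on the support of $\overline\tau$. For $\kappa>0$, integration by parts gives
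\[
\frac d{dt}\int e^{2\kappa p}|\gamma|^2\leq C(\kappa^2+L^{-2})\int e^{2\kappa p}|\gamma|^2+L^2\|\overline\tau\|^2 .
\]
Thus the integral of $|\gamma|^2$ over $\{r\leq(1-\eta/4)L\}$ is at most $e^{C\kappa^2t-\kappa\eta L/2}$. Take $\kappa$ to be a small multiple of $L/t$, and interpolate locally with the $H^k$ bound.
\end{proof}

\subsection{The Approximate Solution}

On each block let $u_t$ be the solution given by Proposition \ref{prop-MA}, and put
\[
\alpha=-d\theta\wedge d^c(u_t-ar),\qquad r_1=(1-\eta/2)L,\qquad \zeta=1-\rho(r-r_1).
\]
Let $W$ and $\nu$ be the vector field and the $1$-form associated with $\gamma$ in \eqref{eqn-exact}. Define, on each half of $M_L$,
\begin{align*}
\sigma&=\bp+a\,d\theta\wedge\ddb r+d\big(\zeta\alpha+(1-\zeta)\gamma\big),\\
Z&=\zeta\nabla H+(1-\zeta)W,\\
E&=\zeta\,\partial_t\alpha+(1-\zeta)\,\partial_t\gamma+d\big((1-\zeta)\nu\big)-\tau_\sigma-Z\hook\sigma .
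\end{align*}
Then $\sigma_0=\varphi[u]$ and $\partial_t\sigma=d(\tau_\sigma+E)+\mathcal L_Z\sigma$. By \eqref{eqn-reduction}, $E$ vanishes on $\{r\leq r_1\}$. By \eqref{eqn-exact}, it vanishes on $\{r\geq r_1+1\}$.

On the remaining region $\{r_1\leq r\leq r_1+1\}$ the form $\bp$ is torsion-free. There Proposition \ref{prop-MA}(b), (c) and interpolation bound any fixed number of derivatives of $u_t-ar$ by $L^Cb(t)^Ce^{-cL^2/t}$. Lemma \ref{lem-neck} does the same for $\gamma$, and the equations convert time derivatives into space derivatives. For $t\leq T$ we have $L^2/t\geq L^{1/4}$. So for any fixed $C$ and $c$, and all large $L$,
\begin{equation}\label{eqn-absorb}
L^Cb(t)^C\leq e^{cL^2/t}\qquad(0<t\leq T).
\end{equation}
It follows that $\sigma$ is a $G_2$-structure on $M_L$ for $t\leq T$, and that for some fixed $c_1>0$
\begin{equation}\label{eqn-error}
\|E\|_{C^{11}}+\|E\|_{H^{10}}\leq\varepsilon(t),\qquad\text{where }\ \varepsilon(t)=e^{-c_1L^2/t}.
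\end{equation}

On $\{r\leq r_1\}$ the form $\sigma$ is \eqref{eqn-product} for the metric $\omega_t$. Elsewhere it differs from $\bp$ by $O(e^{-cL^{1/4}})$ in any fixed $C^j$ norm. By \eqref{eqn-ansatz} and Proposition \ref{prop-MA},
\begin{equation}\label{eqn-torsion}
\sup|\tau_\sigma|^2\leq\frac C{t+t^2},
\end{equation}
and \eqref{eqn-bounded} holds with $k=10$ and $B=b(t)^C$. Here the bound on the injectivity radius follows from the bounds on the metric and its curvature \cite{CGT82}. After pulling back by the isotopy generated by $-Z$, we may assume that \eqref{eqn-approx} holds. This does not affect the estimates, which are intrinsic.

\subsection{Proof of Proposition \ref{prop-T}}

Solve \eqref{eqn-beta} with initial value $\beta_0$. Let $N=N(10)$ and $y=\|\beta\|$.

\emph{The case of Theorem \ref{thm-uniform}.} The family $\sigma$ is smooth on $[0,T]$, so \eqref{eqn-bounded} also holds with some constant $B_0$, which depends on $u_\pm$. Let $B(t)=\min(b(t)^C,B_0)$, a continuous function on $[0,T]$. Consider the maximal interval in $[0,T]$, starting at $0$, on which
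\begin{equation}\label{eqn-bootstrap}
\|\beta\|^2_{H^{10}}\leq L^{-4}B(t)^{-N}.
\end{equation}
On this interval $|\nabla d\beta|^2\leq CL^{-4}$. So Proposition \ref{prop-energy}(a), \eqref{eqn-error} and \eqref{eqn-torsion} give
\[
y'\leq\frac{C_6}t\,y+\varepsilon(t).
\]
They also give $y'\leq C'y+\varepsilon(t)$ with $C'$ depending on $B_0$. As $y(0)=0$, this shows that $y$ vanishes to infinite order at $t=0$. The function $t^{-C_6}\varepsilon(t)$ is increasing on $(0,T]$, and therefore
\[
y(t)\leq\int_0^t(t/s)^{C_6}\varepsilon(s)\,ds\leq t\,\varepsilon(t).
\]
By Proposition \ref{prop-energy}(b) and \eqref{eqn-absorb}, $\frac d{dt}\|\beta\|^2_{H^{10}}\leq(B^Nt^2+1)\varepsilon^2\leq\varepsilon$. Using \eqref{eqn-absorb} once more,
\[
\|\beta\|^2_{H^{10}}\leq t\,\varepsilon(t)\leq\tfrac12L^{-4}B(t)^{-N}.
\]
These steps use only $B\leq b^C$, so the size of $L$ that they require does not depend on $B_0$. Hence $\beta$ exists and satisfies \eqref{eqn-bootstrap} on all of $[0,T]$.

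\emph{The case of Theorem \ref{thm-main}.} Now $B$ is a constant and $\sup|\tau_\sigma|^2\leq C/(1+t)^2$. While \eqref{eqn-bootstrap} holds, the rate in Proposition \ref{prop-energy}(a) has bounded integral over $[0,T]$. With \eqref{eqn-beta0} this gives $y\leq C(e^{-cL}+T\varepsilon(T))$. Part (b) then gives $\|\beta\|_{H^{10}}\leq e^{-cL^{1/4}}$. Again \eqref{eqn-bootstrap} holds on $[0,T]$.

In both cases $\sigma+d\beta$ is, up to isotopy, the Laplacian flow of the given initial data, and $\|\beta(T)\|_{H^{10}}\leq L^{-2}$. The structure $\sigma_T$ has uniformly bounded geometry, and up to a diffeomorphism its metric is uniformly equivalent to that of $\bp$. By \eqref{eqn-torsion}, its torsion has $L^2$ norm at most $C\sqrt L/T=CL^{-5/4}$. This gives \eqref{eqn-final}. The statement about primitives follows from Lemma \ref{lem-primitive}. \qed

\section{Convergence of Solutions}

\subsection{Decay after Time \texorpdfstring{$T$}{T}}

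\begin{prop}\label{prop-converge}
Fix a constant $C$. Suppose that a closed $G_2$-structure on a compact manifold satisfies \eqref{eqn-final}, and that every exact $3$-form $\chi$ has a primitive of $L^2$ norm at most $CL\|\chi\|$. If $L$ is large in terms of $C$, then its Laplacian flow exists for all time and converges smoothly to a torsion-free $G_2$-structure.
\end{prop}

\begin{proof}
Let $Y=\|\tau\|^2=2\int d\tau\wedge\psi+\int\tau\wedge\tau\wedge\varphi$. When we differentiate this expression along the flow, the terms containing $\partial_t\tau$ cancel, because $d\psi=\tau\wedge\varphi$. Also $\tau\wedge\tau\wedge d\tau$ is exact. With \eqref{eqn-variation} we obtain a form of Bryant's identity \cite{Bry06}:
\begin{equation}\label{eqn-Y}
Y'=-2\|d\tau\|^2+\tfrac23\int_M|\tau|^4\vol .
\end{equation}

We first run the flow for a short fixed time and reset the clock. By Theorem \ref{thm-known}(a) and \eqref{eqn-Y}, the hypotheses persist with a larger constant. Let $[0,T_*)$ be the maximal interval on which the flow exists and $\|\varphi_t-\varphi_0\|_{C^2(g_0)}\leq\epsilon_0$, where $\epsilon_0$ is a small absolute constant. On this interval the metrics are uniformly equivalent and have bounded curvature, so the injectivity radius is bounded below. By Theorem \ref{thm-known}(b), all derivatives of $\Rm$ and $\tau$ are uniformly bounded. Interpolation on balls of fixed size gives, for every $j$,
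\begin{equation}\label{eqn-interpolate}
\sup|\tau|\leq C\|\tau\|^{9/10},\qquad \|d\tau\|_{C^j}\leq C_j\|d\tau\|^{9/10}.
\end{equation}

The form $\tau=d^*\varphi$ is coexact, so it is the primitive of $d\tau$ with least norm. Hence $Y\leq CL^2\|d\tau\|^2$. As long as $Y\leq CL^{-5/2}$, we have
\[
\int_M|\tau|^4\vol\leq CL^{-9/4}Y\leq CL^{-1/4}\|d\tau\|^2 .
\]
So for large $L$, equation \eqref{eqn-Y} gives $Y'\leq-\|d\tau\|^2\leq-cL^{-2}Y$ throughout $[0,T_*)$. The integral of $\|d\tau\|^2$ over $[nL^2,(n+1)L^2]\cap[0,T_*)$ is therefore at most $CL^{-5/2}e^{-cn}$. By \eqref{eqn-interpolate} and H\"older's inequality,
\[
\int_0^{T_*}\|\partial_t\varphi\|_{C^2}\,dt\leq C\sum_{n\geq0}(L^2)^{11/20}\big(L^{-5/2}e^{-cn}\big)^{9/20}\leq CL^{-1/40}.
\]
For large $L$ this is less than $\epsilon_0/2$, so $T_*=\infty$ by Theorem \ref{thm-known}(a). Since $Y$ decays exponentially and all derivatives of $\tau$ are bounded, $\partial_t\varphi=d\tau$ decays exponentially in every $C^j$ norm. Hence $\varphi_t$ converges smoothly to a closed $G_2$-structure with $\tau=0$.
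\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Combine Propositions \ref{prop-T} and \ref{prop-converge}. The limit has holonomy $G_2$ because $M_L$ is simply connected.
\end{proof}

\subsection{Identification of the Limit}

\begin{proof}[Proof of Theorem \ref{thm-uniform}]
Existence and convergence follow from Propositions \ref{prop-T} and \ref{prop-converge}. It remains to identify the limit.

Along a continuous path of cohomologous initial data whose flows all converge, the isotopy class of the limit is constant. Indeed, let $\varphi_t$ converge to $\varphi_\infty$, and choose $t_1$ with $\varphi_{t_1}$ in the interior of the neighbourhood $\mathcal U$ of Theorem \ref{thm-known}(c). Apply Proposition \ref{prop-energy} with $\sigma=\varphi_t$ and $E=0$. It shows that the flow of any sufficiently close cohomologous structure lies in $\mathcal U$ at time $t_1$, up to isotopy. So the isotopy class of the limit is locally constant.

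On each block, follow the potentials $\zeta u_t$ as $t$ goes from $0$ to $1$, and then $s\zeta u_1$ as $s$ goes from $1$ to $0$. By Proposition \ref{prop-MA}, they satisfy the hypotheses of the theorem with $\eta/4$ in place of $\eta$, and with a larger $A$ that is independent of $L$ and $u_\pm$. After increasing $L_0$, all the corresponding flows converge. So the limit is isotopic to that of the flow starting at $\bp$.

Finally, Kovalev's torsion-free structure is cohomologous to $\bp$ and differs from it by $O(e^{-cL})$ in $C^2$; see \cite[Theorem 5.34]{Kov03} and \cite[\S2.2]{CGN15}. Proposition \ref{prop-converge} applies at every point of the segment between the two. Kovalev's structure is a fixed point of the flow, so it represents the isotopy class of the limit.
\end{proof}

\subsection{Initial Data Far from the Limit}

\begin{proof}[Proof of Corollary \ref{cor-large}]
Fix a matching pair of Ricci-flat blocks and a small $\epsilon>0$. By \eqref{eqn-ansatz}, the volume density of $\varphi[u]$ relative to $\bp$ is $H$.

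We first work in a slab $\{n<r<n+1\}$ of the limiting cylinder. Near each point the K\"ahler form has a potential $P=|z|^2+O(|z|^3)$. By the Vitali covering theorem, finitely many disjoint sublevel sets $D=\{P<p\}$ of such potentials cover all but a fraction $\epsilon$ of the slab. In each $D$ replace $P$ by $h(P)$. Here $h$ is smooth and convex, $h(x)=x$ near $p$, and $h'=\epsilon$ on $[0,p']$ for some $p'<p$.

The resulting form is K\"ahler. It has $H=\epsilon$ on $\{P<p'\}$, and $\int_DH^3=\Vol(D)$ by Stokes' theorem. If $p'$ is close to $p$, H\"older's inequality shows that the shell $\{p'\leq P<p\}$ contributes at most $\epsilon\Vol(D)$ to $\int_DH$. We have thus found a potential, compactly supported in the slab, for which $H$ has average at most $3\epsilon$.

Place a translate of this potential in each slab of $V_\pm$ with $n_0\leq n\leq(1-\epsilon)L-1$. The blocks converge to their cylinders. So for a large fixed $n_0$, the sums $u_\pm$ satisfy \eqref{eqn-hyp} with $A$ independent of $L$, and $H$ has average at most $4\epsilon$ on these slabs.

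Next, take a holomorphic chart in $\{r<n_0\}\subset V_+$ and a non-zero cutoff function $\zeta_0$ supported in it. Add to $u_+$ the function $\kappa j^{-2}\zeta_0\sin(j\Re z^1)$, where $\kappa>0$ is small and fixed. Then \eqref{eqn-hyp} holds uniformly in $j$, while $\int|dH|^2\geq cj^2$ over the chart for large $j$. Call the resulting $G_2$-structures $\varphi^j$.

Fix $L$ so large that Theorem \ref{thm-uniform} applies with $\eta=\epsilon$, and so that $\Vol(M_L,\varphi^j)<6\epsilon\Vol(M_L,\bp)$ for all $j$. The flows of all the $\varphi^j$ and of $\bp$ have the same limit $\varphi_\infty$ up to isotopy. Volume does not decrease along the Laplacian flow \cite{Bry06}, so $\Vol(M_L,\bp)\leq\Vol(M_L,\varphi_\infty)$. By \eqref{eqn-ansatz}, $\|\tau^j\|\to\infty$. Replacing $\epsilon$ by $\epsilon/6$ completes the proof.
\end{proof}

\end{document}
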